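\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\heading}[1]{\vspace{1cm}\centerline{\bf #1}\vspace{0.6cm}}

\title[Atomic decomposition and coupled tent maps]{Atomic decomposition and the collective motion of globally coupled tent maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study infinitely many tent maps coupled through their mean field, with strength $\epsilon$. For almost every slope and typical initial densities the mean field does not converge, however small $\epsilon>0$ is, and it oscillates with amplitude $\exp(-\epsilon^{-2+o(1)})$. This proves the collective motion, and the exponent $2$, predicted by Ershov and Potapov.
\end{abstract}

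\maketitle
\tableofcontents

\heading{I. INTRODUCTION.}

Arbieto and Smania \cite{AS} estimate a transfer operator by writing a density as a sum of atoms, multiples of indicator functions of simple sets, and following each atom as it is stretched and cut. Smania \cite{S} carried this out for many expanding maps. Here we study a \emph{nonlinear} transfer operator, and some of our bounded variation estimates follow indicators of intervals in a similar way.

Let $f(x)=1-a|x|$ on $[-1,1]$, with $a\le 2$. Consider $N$ particles that move by
\begin{equation}\label{particles}
x_i(n+1)=(1-\epsilon)f(x_i(n))+\epsilon h^N_n,\qquad h_n^N=\frac1N\sum_{j=1}^N f(x_j(n)).
\end{equation}
If the $x_i(0)$ are independent with density $\rho_0$, then for each $n$ the mean field $h_n^N$ converges almost surely to $h_n=\int f\rho_n$. Here $\rho_{n+1}$ is the push-forward of $\rho_n$ by $(1-\epsilon)f+\epsilon h_n$. Our parameters are $\epsilon$ and the slope $\lambda=(1-\epsilon)a\in(\sqrt2,2)$. In this range the tent map of slope $\lambda$ is mixing. So without coupling the \emph{amplitude}
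$$A(\rho_0)=\limsup_n h_n-\liminf_n h_n$$
vanishes for every $\rho_0$.

Kaneko \cite{Ka} observed that in globally coupled maps the mean field may keep fluctuating as $N$ grows. He called this a violation of the law of large numbers. For tent maps, Ershov and Potapov \cite{EP} argued that the fluctuations typically survive at \emph{arbitrarily weak} coupling, with an amplitude of about $\exp(-C/\epsilon^{2})$. See also Chawanya and Morita \cite{CM} and Nakagawa and Komatsu \cite{NK}. These works are heuristic and numerical. The closest theorem, by Keller \cite{Ke}, points the other way: there is no violation at weak coupling for mixing tent maps whose critical orbit lands on a fixed point.

We prove that for Lebesgue almost every $\lambda$, all small $\epsilon>0$ and typical $\rho_0$,
$$A(\rho_0)=\exp(-\epsilon^{-2+o(1)}).$$
Table 1 lists the results. As far as we know, even the positivity of $A(\rho_0)$ was open.

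\begin{table}[h]
\centering\small
\begin{tabular}{lll}
\toprule
Initial condition & Conclusion & Theorem\\
\midrule
Every density & $A\le \exp(-\epsilon^{-2+\eta})$ & \ref{upper}\\
Generic or random density & $A\ge \exp(-\epsilon^{-2-\eta})$ & \ref{lower}\\
$N$ particles in equilibrium & $h^N_n$ leaves equilibrium in time $O(\log N)$ & \ref{finite}\\
\bottomrule
\end{tabular}
\vspace{2mm}
\caption{Results for almost every slope, every $\eta>0$ and all $0<\epsilon<\epsilon_0(\lambda,\eta)$.}
\end{table}

The mechanism is the following. A translation of size $\delta$ creates atoms of length $\delta$ at the jumps of the invariant density. They travel along the critical orbit for about $L=\log(1/\delta)/\log\lambda$ steps, and then they are mixed. For a typical slope their contributions to the mean field add up like a random walk, so the feedback has gain about $\epsilon\sqrt L$. Perturbations are damped if $L\ll\epsilon^{-2}$ and amplified if $L\gg\epsilon^{-2}$.

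Part II contains the estimates on atoms and on critical orbits. Part III treats the linearized equation and Part IV the true one. Part V discusses earlier work and what our theorems leave open.

\heading{II. THE MAIN INGREDIENTS.}

\section{Atoms and compositions of tent maps}

Let $T(y)=1-\lambda|y|$ and $c_n=T^n(0)$. The \emph{core} is $[c_2,c_1]$. We use the following classical facts for $\lambda\in(\sqrt2,2)$, see \cite{ITN,HK}. Every interval in the core eventually covers the core. There is a unique invariant probability density $\bar\rho$. It is mixing, has bounded variation, and is bounded away from zero on the core. If $0$ is not periodic, its distributional derivative is
\begin{equation}\label{jumps}
d\bar\rho=-\sum_{j\ge1}\beta_j\delta_{c_j},\qquad \beta_j=\frac{\beta_1}{(T^{j-1})'(c_1)},\quad \beta_1>0,\quad \sum_j\beta_j=0.
\end{equation}
Put $\bar m=\int|y|\bar\rho$ and $\varphi(y)=|y|-\bar m$.

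Fix $\lambda_*\in(\sqrt2,2)$ and $X=[-b,b]$, where $1<b<1/(\lambda_*-1)$. Let $T_u=T+u$. If $\delta_0$ is small, then $T_uX\subset X$ whenever $|u|\le\delta_0$ and $\lambda\in U=[\lambda_*-\delta_0,\lambda_*+\delta_0]$. Moreover some iterate of $T$ maps $X$ into the core. Given a sequence $(u_j)$, write
$$T_{j,n}=T_{u_{n-1}}\circ\dots\circ T_{u_j}.$$
The transfer operators of $T$ and $T_{j,n}$ are $\Phi$ and $\Phi_{j,n}$. That of $T_u$ is $\tau_u\Phi$, where $\tau_ug=g(\cdot-u)$.

Functions on $X$ are extended by zero, and $\Var$ is the variation on $\mathbb R$. Our \emph{atoms} are the indicators $1_Q$ of intervals. The formula $g=\int_0^\infty(1_{g>t}-1_{g<-t})\,dt$ decomposes a real function of bounded variation into atoms. Both $\Var g$ and $|g|_1$ are additive in this decomposition. We say that an interval is \emph{cut} at each time when its image has $0$ in its interior.

\begin{proposition}\label{LY}
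If $\delta_0$ is small, there are $C$ and $\gamma<1$ such that the following holds for all $\lambda\in U$ and all sequences with $|u_j|\le\delta_0$.
\begin{itemize}
\item[A.] An interval shorter than $1/3$ is cut at most once in two steps.
\item[B.] $\Var\Phi_{0,n}g\le C\gamma^n\Var g+C|g|_1$.
\item[C.] If $\int g=0$ then $\Var\Phi_{0,n}g\le C\gamma^n\Var g$.
\end{itemize}
\end{proposition}

\begin{proof}
If $Q$ is cut at both steps, then $T_{u_0}Q\supset[0,1+u_0]$. This gives A.

So $\Phi_{0,2}1_Q$ is $\lambda^{-2}$ times a sum of at most two atoms if $|Q|<1/3$, and of at most four otherwise. Hence
$$\Var\Phi_{0,2}g\le2\lambda^{-2}\Var g+12|g|_1$$
for atoms, and therefore for all real $g$. Since $\lambda^2>2$, we get B.

Let $\Phi_*$ be the operator for $\lambda_*$ and $u=0$. Mixing and B give a spectral gap \cite{HK}, so $|\Phi_*^kg|_1\le C\gamma_*^k\Var g$ if $\int g=0$, with $\gamma_*<1$. Checking on atoms, $|(\tau_u\Phi-\Phi_*)g|_1\le C\delta_0\Var g$. Thus $|\Phi_{0,k}g|_1\le C(\gamma_*^k+k\delta_0)\Var g$, and B gives
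$$\Var\Phi_{0,2k}g\le C(\gamma^k+\gamma_*^k+k\delta_0)\Var g .$$
Choose $k$, and then $\delta_0$, so that the factor is at most $1/2$. Iterating and increasing $\gamma$, we get C.
\end{proof}

For $|v|\le\delta_0$ the invariant density of $T_v$ is $\bar\rho^v(y)=\bar\rho(y/(1+v))/(1+v)$. For every density $\rho_0$ on $X$,
$$\Phi_{0,n}\rho_0-\bar\rho^v=\Phi_{0,n}(\rho_0-\bar\rho^v)+\sum_{j<n}\Phi_{j+1,n}(\tau_{u_j-v}-1)\bar\rho^v .$$
The $j$-th term has $L^1$ norm at most $C\min(|u_j-v|,\gamma^{n-j})$. So
\begin{equation}\label{close}
|\Phi_{0,n}\rho_0-\bar\rho^v|_1\le|\Phi_{0,n}(\rho_0-\bar\rho^v)|_1+C\sum_{j<n}\gamma^{(n-j)/2}|u_j-v|^{1/2}.
\end{equation}
The first term on the right is at most $C\gamma^n\Var\rho_0$. By approximation it tends to zero for every $\rho_0\in L^1$.

\section{The self-consistent equation}\label{self}

Take $\lambda_*=\lambda$. Put $\kappa=\epsilon a=\epsilon\lambda/(1-\epsilon)$ and $p=1/(1+\kappa\bar m)$. In the variable $y=x/p$, both the densities and the empirical measures of \eqref{particles} obey
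\begin{equation}\label{sc}
\mu_{n+1}=(T_{u_n})_*\mu_n,\qquad u_n=-\kappa\int\varphi\,d\mu_n .
\end{equation}
The mean field is $h_*+pu_n/\epsilon$, where $h_*=1-ap\bar m$. The density $\bar\rho$ is a stationary solution, which we call the \emph{equilibrium}.

From now on we work in the variable $y$. Initial measures live on $I=[-1/p,1/p]$. For small $\kappa$ we have $I\subset X$ and, by induction, $|u_n|\le b\kappa\le\delta_0$.

\begin{lemma}\label{osc}
If $\mu_0$ has a density and $\omega=\limsup u_n-\liminf u_n$, then $\limsup|u_n|\le C\sqrt\omega$.
\end{lemma}

\begin{proof}
Use \eqref{close} with $v=\limsup u_n$, and note that $\int\varphi\bar\rho^v=\bar mv$. Along a subsequence with $u_n\to v$ we obtain $|v+\kappa\bar mv|\le C\sqrt\omega$. Finally $\limsup|u_n|\le|v|+\omega$.
\end{proof}

Define the bounded sequence
$$\psi_k=-\int|T^{k-1}y|\,d\bar\rho(y),\qquad k\ge1 .$$
When \eqref{jumps} holds we have $\psi_k=\sum_j\beta_j|c_{j+k-1}|$.

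\begin{lemma}\label{diff}
Let $(\mu_n,u_n)$ and $(\tilde\mu_n,\tilde u_n)$ solve \eqref{sc}, where $\tilde\mu_n$ has a density $\tilde\rho_n$ of bounded variation. Let $T_{j,n}$ refer to the sequence $u$. Then $v=u-\tilde u$ satisfies
\begin{equation}\label{main}
v_n+\kappa\sum_{j<n}\psi_{n,j}v_j=-\kappa g_n,\qquad g_n=\int|T_{0,n}y|\,d(\mu_0-\tilde\mu_0),
\end{equation}
for numbers $\psi_{n,j}$ with the following properties.
\begin{itemize}
\item[A.] $\psi_{n,j}v_j=\int|y|\,\Phi_{j+1,n}(\tau_{v_j}-1)\tilde\rho_{j+1}$ and $|\psi_{n,j}|\le b\Var\tilde\rho_{j+1}$.
\item[B.] If $|u_i|,|\tilde u_i|\le\delta$ for $j\le i<n$, then
$$|\psi_{n,j}-\psi_{n-j}|\le C\lambda^{n-j}\big(\delta\Var\tilde\rho_{j+1}+|\tilde\rho_{j+1}-\bar\rho|_1\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Iterate the identity
$$\mu_{j+1}-\tilde\mu_{j+1}=(T_{u_j})_*(\mu_j-\tilde\mu_j)+(\tau_{v_j}-1)\tilde\rho_{j+1}$$
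and integrate $|y|$. Since $(\tau_v-1)\rho=-v\int_0^1\tau_{tv}\,d\rho\,dt$, we obtain \eqref{main} and A with
$$\psi_{n,j}=-\int_0^1\!\!\int|T_{j+1,n}(y+tv_j)|\,d\tilde\rho_{j+1}(y)\,dt .$$
The points $y+tv_j$ that occur here lie in $T_{\tilde u_j+tv_j}X\subset X$.

For B, the integrand differs from $|T^{n-j-1}y|$ by at most $C\delta\lambda^{n-j}$. The latter function is $\lambda^{n-j}$-Lipschitz, so we may integrate it by parts against $d(\tilde\rho_{j+1}-\bar\rho)$.
\end{proof}

\section{Typical slopes}

Let $S(z)=\sum_{n\ge1}|c_n|z^n$. For an integer $K$ and an angle $\theta$, consider the radial segment
$$\Gamma_\theta=\{e^{i\theta-t/K}\colon 1\le t\le2\}.$$
A triple $(\theta,P,Q)$ is \emph{$(d,K)$-admissible} if $P$ and $Q$ are polynomials of degree at most $d$, their coefficients have modulus at most $K$, and $|P|\ge K^{-d}$ on $\Gamma_\theta$.

\begin{proposition}\label{typical}
Almost every $\lambda\in(\sqrt2,2)$ has the following properties, for every $\nu\in(0,1/10)$ and every $d$.
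\begin{itemize}
\item[A.] $\inf_{n\ge1}n^3|c_n|>0$.
\item[B.] $\sup_{|z|=1}|\sum_{k\le L}\psi_kz^k|=O(L^{1/2+\nu})$.
\item[C.] For all large $K$ and all $(d,K)$-admissible triples, $\max_{\Gamma_\theta}|S-Q/P|\ge K^{1/2-\nu}$.
\end{itemize}
\end{proposition}

We call such slopes \emph{typical}. It suffices to consider $\lambda\in U$ and countably many $\nu$. We first study the orbit of a random point, and then pass to the critical orbit.

\subsection{Random orbits} In this section $\mathbb P$ and $\mathbb E$ refer to a point $x$ chosen uniformly in $X$.

\begin{lemma}\label{cumulant}
Let $Y=\sum_{k=1}^ns_k\varphi(T^{k-1}x)$, with $s_k\in[-1,1]$, and let $V=\int Y^2\bar\rho$. There is $\zeta_0>0$ such that, uniformly in $\lambda\in U$ and in complex $|\zeta|\le\zeta_0$,
$$\mathbb E\,e^{\zeta Y}=\exp\big(\zeta^2V/2+O(|\zeta|+n|\zeta|^3)\big),\qquad C^{-1}\sum s_k^2\le V\le C\sum s_k^2 .$$
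\end{lemma}

\begin{proof}
On functions of zero integral put $\|g\|=\sum_{k\ge0}\Var\Phi^kg$. This norm is equivalent to $\Var$, and $\Phi$ contracts it by a uniform factor. Fix $A_0$ such that the uniform density lies in the cone
$$\Big\{\alpha\bar\rho+g\colon \int g=0,\ \|g\|\le A_0|\alpha|\Big\}.$$
Multiplication by $e^{\zeta s_k\varphi}-1$ has norm $O(|\zeta|)$. So for small $\zeta$ the operator $\Phi(e^{\zeta s_k\varphi}\,\cdot)$ preserves the cone and multiplies $\alpha$ by $1+O(|\zeta|)$. Thus $\log\mathbb Ee^{\zeta Y}$ is analytic and bounded by $n$ on a fixed disc.

By Proposition \ref{LY}.C, $\mathbb EY=O(1)$. Also, for $j\le k$, the integrals of $\varphi\circ T^j\cdot\varphi\circ T^k$ against the uniform density and against $\bar\rho$ differ by $O(\gamma^k)$. Hence $\mathbb EY^2=V+O(1)$. The expansion follows from Cauchy's estimates.

Next, $V=\frac1{2\pi}\int|\sum s_ke^{ik\theta}|^2\sigma_\lambda(\theta)\,d\theta$, where
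$$\sigma_\lambda(\theta)=\sum_{k\in\mathbb Z}e^{ik\theta}\int\varphi\cdot\varphi\circ T^{|k|}\,\bar\rho .$$
By Proposition \ref{LY}.C this function is continuous in $(\lambda,\theta)$. It remains to show that it has no zeros.

Put $z=e^{i\theta}$ and define on the core
$$G=\sum_{j\ge1}z^{-j}\Phi^j(\varphi\bar\rho)/\bar\rho,\qquad \xi=\varphi+G-zG\circ T .$$
Then $G$ has bounded variation and $\Phi(\xi\bar\rho)=0$. So the functions $\xi\circ T^k$ are orthogonal in $L^2(\bar\rho)$. The sums $\sum_{k<n}z^k(\varphi-\xi)\circ T^k$ telescope, and hence $\sigma_\lambda(\theta)=\int|\xi|^2\bar\rho$.

Suppose that this vanishes. Then $zG\circ T=G+\varphi$ off a countable set, so $G(y)=G(-y)$ for almost every small $y$. Now iterate the same identity along the inverse branch $y\mapsto(1-y)/\lambda$. This branch maps the core onto $[0,1]$ and contracts to $1/(1+\lambda)$. The images of $y$ and $-y$ are always on the same side of this point, where $G$ has one-sided limits. Therefore
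$$G(y)-G(-y)=2y\sum_{j\ge1}(-\lambda z)^{-j}=\frac{-2y}{1+\lambda z}\ne0,$$
a contradiction.
\end{proof}

\subsection{From random orbits to the critical orbit}

\begin{lemma}\label{transfer}
Almost every $\lambda\in U$ satisfies Proposition \ref{typical}.A. Moreover, let $E_n\subset\mathbb R^n$ have closed $3n^{-4}$-neighbourhood $E_n^+$ in the maximum norm. Suppose that for all large $n$ and all $\lambda\in U$,
$$\mathbb P\big((x,Tx,\dots,T^{n-1}x)\in E_n^+\big)\le n^{-10}.$$
Then for almost every $\lambda\in U$ we have $(c_1,\dots,c_n)\notin E_n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $\mathcal P_n$ be the partition of $U$ into intervals by the zeros of $c_1,\dots,c_{n-1}$. On each interval we have the well-known bounds \cite{BM}
\begin{equation}\label{transv}
C^{-1}\lambda^n\le|\partial_\lambda c_n|\le C\lambda^n,\qquad n\ge2 .
\end{equation}
To see the lower one, note that $e_n=|\partial_\lambda c_n|-1/(\lambda-1)$ satisfies $e_{n+1}\ge\lambda e_n$. Direct computation gives $e_3\ge1/2$ for $\lambda\ge1.6$ and $e_5\ge1/2$ for $\lambda\le1.6$, and the earlier derivatives do not vanish.

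By \eqref{transv} and induction, distinct intervals of $\mathcal P_n$ have distinct sign sequences for $(c_1,\dots,c_{n-1})$. Also $|J|\le C\lambda_J^{-n}$ for $J\in\mathcal P_n$, where $\lambda_J=\inf J$.

Put $W_n=\sum_{J\in\mathcal P_n}\lambda_J^{-n}$. An interval $J\in\mathcal P_n$ splits into at most two elements of $\mathcal P_{n+2}$, unless both $c_n$ and $c_{n+1}$ have a zero in $J$. In that case it splits into at most four, and $|J|\ge\lambda_J^{-n}/C$. So $W_{n+2}\le2(\min U)^{-2}W_n+C$, and $W_n$ is bounded. It follows that $\{\lambda\colon|c_n|\le t\}$ has measure $O(t)$. Hence $\{\min_{k\le n}|c_k|\le n^{-3}\}$ has measure $O(n^{-2})$, and the Borel--Cantelli lemma gives the first claim.

Let $B_n$ be the set of $\lambda$ with $(c_1,\dots,c_n)\in E_n$ and $\min_{k\le n}|c_k|>n^{-3}$. Divide $U$ into $n^4$ equal intervals. Fix one of them, $U'$, and a point $\lambda_0\in U'$. Suppose that $J\in\mathcal P_n$ contains some $\lambda\in B_n\cap U'$. Starting from any $x_n$ within $n^{-4}$ of $c_n(\lambda)$, define backwards
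$$x_k=\operatorname{sign}(c_k(\lambda))\,(1-x_{k+1})/\lambda_0 .$$
By induction $|x_k-c_k(\lambda)|\le3n^{-4}$. So $(x_1,\dots,x_n)$ is an orbit for the slope $\lambda_0$, it has the signs of $J$, and it lies in $E_n^+$.

The points $x_1$ obtained in this way fill an interval of length $2n^{-4}\lambda_0^{1-n}$. Different $J$ give disjoint intervals. Thus at most $Cn^{-6}\lambda_0^n$ intervals $J$ meet $B_n\cap U'$, and each has length at most $C\lambda_0^{-n}$. So $B_n$ has outer measure $O(n^{-2})$, and we apply Borel--Cantelli again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typical}.B]
Let $E_n$ be the set of $y\in[-1,1]^n$ such that for every $m\in[0,1]$
$$\max_{k\le n}\max_{|z|=1}\Big|\sum_{j\le k}(|y_j|-m)z^j\Big|\ge n^{1/2+\nu}.$$
For a random orbit in $E_n^+$, take $m=\bar m$ and restrict $z$ to a net of $n^2$ points. Apply Lemma \ref{cumulant} with $\zeta=\pm n^{-1/2}$ to the real and imaginary parts. By Markov's inequality the probability of $E_n^+$ is $O(n^3e^{-n^\nu/4})$.

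So for almost every $\lambda$ and large $L$ we have $(c_1,\dots,c_{2L})\notin E_{2L}$. Let $m$ witness this. Since $\sum\beta_j=0$,
$$\sum_{k\le L}\psi_kz^k=\sum_j\beta_j\sum_{k\le L}(|c_{j+k-1}|-m)z^k .$$
The inner sum is $O(L^{1/2+\nu})$ for $j\le L$. The terms with $j>L$ add up to $O(L\lambda^{-L})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typical}.C]
Put $n=\lfloor K^{1.1}\rfloor$ and $r=K^{1/2-\nu}$. For a fixed integer $D$, chosen below, let
$$z_l=\exp\big(i\theta-(1+l/D)/K\big)\in\Gamma_\theta,\qquad 1\le l\le D .$$
Let $E_n$ be the set of $y\in[-1,1]^n$ such that, for some admissible triple,
$$\Big|\sum_{k\le n}|y_k|z_l^k-\frac{Q(z_l)}{P(z_l)}\Big|\le2r\quad\text{for all }l .$$
For $n$ not of this form let $E_n$ be empty. The terms of $S$ beyond $n$ are negligible on $\Gamma_\theta$, so it suffices to check the hypothesis of Lemma \ref{transfer}.

With an error of at most $1$ we may restrict the triple to a net of $K^B$ admissible triples. Here $B$ depends on $d$ \emph{but not on $D$}. If a random orbit is in $E_n^+$, then for some triple of the net the vector
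$$Z=\Big(\operatorname{Re}\sum_{k\le n}\varphi(T^{k-1}x)z_l^k\Big)_{l\le D}$$
lies in a cube of side $6r$ determined by that triple. Esseen's inequality \cite{Es} bounds the probability of any such cube by
\begin{equation}\label{esseen}
C_D\,r^D\int_{|t|\le1/r}|\mathbb E\,e^{it\cdot Z}|\,dt .
\end{equation}
The coefficient of $\varphi(T^{k-1}x)$ in $t\cdot Z$ is $\cos(k\theta)q_t(k/K)$, where $q_t(s)=\sum_lt_le^{-(1+l/D)s}$. We claim that for large $K$ and all $\theta$ and $t$,
$$\sum_{k\le n}\cos^2(k\theta)\,q_t(k/K)^2\ge c_DK|t|^2 .$$
Indeed, take any sequence with $K\to\infty$ along which $t$ converges on the unit sphere and $K\operatorname{dist}(\theta,\pi\mathbb Z)$ tends to some $\alpha\in[0,\infty]$. If $\alpha<\infty$, the sum divided by $K$ tends to $\int_0^\infty\cos^2(\alpha s)q_t^2\,ds$. If $\alpha=\infty$, summation by parts shows that it tends to $\frac12\int_0^\infty q_t^2\,ds$. Both limits are positive, which proves the claim.

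Apply Lemma \ref{cumulant} with $\zeta=i\sqrt D|t|$. Since $nr^{-3}\to0$, we get $|\mathbb Ee^{it\cdot Z}|\le2e^{-c_D'K|t|^2}$. So \eqref{esseen} is $O(K^{-\nu D})$. Choose $D$ with $\nu D>B+12$.
\end{proof}

\heading{III. THE LINEAR MODEL.}

\section{An unstable mode}

From now on $\lambda$ is typical, and constants may depend on it. The linearization of \eqref{main} at the equilibrium is $v_n+\kappa\sum_k\psi_kv_{n-k}=-\kappa g_n$. For the generating functions $\hat v(z)=\sum v_nz^n$ it reads $F\hat v=-\kappa\hat g$, where
$$F=1+\kappa\Psi,\qquad\Psi(z)=\sum_{k\ge1}\psi_kz^k .$$
If $F(z_0)=0$ with $|z_0|<1$, a bounded solution exists only when $\hat g(z_0)=0$. To carry this obstruction to the nonlinear equation we also need circles on which $F$ is not too small.

\begin{proposition}\label{zero}
Let $\eta\in(0,1)$, $K=\lceil\kappa^{-2-\eta}\rceil$ and $r_1=0.9$. For small $\kappa$ the following holds.
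\begin{itemize}
\item[A.] $F$ has a zero $z_0$ with $0.95\le|z_0|\le e^{-1/(2K)}$.
\item[B.] There is $r_2\in[e^{-1/(4K)},e^{-1/(8K)}]$ such that $|F|\ge\exp(-\log^3K)$ on the circles $|z|=r_1$ and $|z|=r_2$.
\item[C.] The function $\chi(y)=\sum_{k\ge0}z_0^k|T^ky|$ has oscillation at least $1/(C\kappa)$ on every interval $Q\subset X$ with $|Q|\ge1/3$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $F=1+O(\kappa)$ on each compact subset of the unit disc. This takes care of $r_1$ and of the bound $|z_0|\ge0.95$.

Put $\alpha=\eta/(4+2\eta)$, so that $\kappa K^{1/2}\ge K^\alpha$, and put $\nu=\alpha/20$. We use the coordinate $z=e^{-w/K}$. Proposition \ref{typical}.B and Abel summation give $|\Psi(z)|\le C(1-|z|)^{-1/2-\nu}$. Hence
\begin{equation}\label{above}
|F|\le M:=\kappa K^{1/2+2\nu}\le K\qquad\text{for }\operatorname{Re}w\ge1/100 .
\end{equation}
Exchanging the order of summation, $\Psi=\Delta S-R$, where
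$$\Delta(z)=\sum_j\beta_jz^{1-j},\qquad R(z)=\sum_j\beta_j\sum_{1\le n<j}|c_n|z^{n+1-j}.$$
Both functions are analytic for $|z|>1/\lambda$, and $\Delta(\infty)=\beta_1\neq0$. So $\Delta$ has finitely many zeros near the unit circle. Thus there is an integer $q$ such that $|\Delta|\ge K^{-q}$ on every $\Gamma_\theta$, for large $K$.

Let $P$ and $Q$ be the Taylor polynomials of degree $d=q+1$ of $\Delta$ and $R-1/\kappa$ at $e^{i\theta}$. The errors on $\Gamma_\theta$ are $O(K^{-q-2})$, so the triple is admissible. Also $S=O(K)$ on $\Gamma_\theta$. By Proposition \ref{typical}.C there is $z_\theta\in\Gamma_\theta$ with
\begin{equation}\label{below}
|F(z_\theta)|\ge\tfrac13\kappa|\Delta(z_\theta)|K^{1/2-\nu}\ge K^{-q}.
\end{equation}

\noindent{\bf Proof of A.} Suppose that, along a sequence $\kappa\to0$, $F$ has no zero in $|z|<e^{-1/(2K)}$. Then $H=\log(M/|F|)$ is harmonic and nonnegative there, and $H(0)=\log M$. The measures
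$$\frac{H(e^{i\theta-1/K})}{\log M}\,\frac{d\theta}{2\pi}$$
are probabilities. Their Poisson integrals $H(e^{-1/K}z)/\log M$ tend to $1$. So they converge weakly to $d\theta/2\pi$.

Fix a closed arc of the unit circle on which $\Delta\ne0$. For $\theta$ in this arc, \eqref{below} gives $H(z_\theta)\le3\nu\log K+C$. Harnack's inequality in $\operatorname{Re}w>1/2$ then gives
$$H(e^{i\theta-1/K})\le3H(z_\theta)\le10\nu\log K\le\tfrac12\log M$$
on the whole arc. This contradicts the weak convergence.

\noindent{\bf Proof of B.} Fix $\theta$ and consider the rectangle $1/10\le\operatorname{Re}w\le2$, $|\operatorname{Im}w+K\theta|\le1$. Map $\operatorname{Re}w>1/100$ conformally onto the unit disc, sending the point of the rectangle that corresponds to $z_\theta$ to the origin. The rectangle goes into a fixed compact disc.

By \eqref{above}, \eqref{below} and Jensen's formula, $F$ has $O(\log K)$ zeros in a slightly larger disc. Divide $F$ by the Blaschke product of these zeros and apply Harnack's inequality to the quotient. This gives $\log|F|\ge-C\log^2K$ at the points of the rectangle whose distance to all zeros is at least $K^{-2}$.

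The annulus $1/10\le\operatorname{Re}w\le2$ is covered by $O(K)$ rectangles, so it contains $O(K\log K)$ zeros. Choose $t\in[1/8,1/4]$ at distance at least $K^{-2}$ from their real parts, and let $r_2=e^{-t/K}$.

\noindent{\bf Proof of C.} We have $z_0\sum_j\beta_j\chi(c_j)=\Psi(z_0)=-1/\kappa$ and $\sum\beta_j=0$. So the oscillation of $\chi$ on the core is at least $1/(C\kappa)$. There is $k_0$, independent of $Q$, such that $T^{k_0}Q$ contains the core. Finally $\chi=z_0^{k_0}\chi\circ T^{k_0}+O(1)$.
\end{proof}

\heading{IV. COLLECTIVE MOTION.}

Since $\kappa$ is comparable to $\epsilon$ and $\eta$ is arbitrary, it is enough to prove each theorem below for $\eta<1$ and with $2\eta$ in place of $\eta$ in the conclusion.

\section{The amplitude is small}

\begin{theorem}\label{upper}
Let $\lambda$ be typical and $\eta>0$. For all small $\epsilon>0$, every probability density $\rho_0$ satisfies
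$$A(\rho_0)\le\exp(-\epsilon^{-2+\eta}).$$
\end{theorem}

\begin{proof}
We may assume that $\delta=\limsup|u_n|$ is positive. Put $L=\lfloor\log_\lambda(1/\delta)\rfloor$, which is large since $\delta\le b\kappa$. As $A(\rho_0)\le2\lambda^{-L}/\epsilon$, it suffices to rule out $L\le\kappa^{-2+\eta}$. Assume this inequality.

Apply Lemma \ref{diff} with the equilibrium as second solution, so that $v=u$. Choose $j_0$ such that $|u_j|\le2\delta$ for $j\ge j_0$. By Proposition \ref{LY}.C, both $g_n$ and the terms of \eqref{main} with $j<j_0$ tend to zero. For $j\ge j_0$ put $k=n-j$.

\noindent{\bf Young atoms.} For $k\le L$, Lemma \ref{diff}.B gives $|\psi_{n,j}-\psi_k|\le C\delta\lambda^k$. These bounds add up to $O(1)$.

\noindent{\bf Old atoms.} By \eqref{jumps},
$$(\tau_{u_j}-1)\bar\rho=\pm\sum_i\beta_i1_{Q_i},$$
where $Q_i$ is the interval between $c_i$ and $c_i+u_j$. Let $L'=L-\lceil4\log_\lambda L\rceil$. We claim that each $Q_i$ is cut at most once in its first $L'$ steps.

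Suppose that it is cut twice, $l$ steps apart. At the second cut its image has length at most $2\delta\lambda^{L'}$. It contains $0$ and a point within $C\delta\lambda^l$ of $c_l$. So $|c_l|\le CL^{-4}$ with $l\le L$. This contradicts Proposition \ref{typical}.A.

Thus after $L'$ steps $1_{Q_i}$ has become $\lambda^{-L'}$ times a sum of at most two atoms, and
$$\Var\Phi_{j+1,j+1+L'}(\tau_{u_j}-1)\bar\rho\le C\lambda^{-L'}\le CL^4\delta .$$
By Proposition \ref{LY}.C and Lemma \ref{diff}.A, we get $|\psi_{n,j}u_j|\le C\delta\min(1,L^4\gamma^{k-L})$ for $k>L$. These bounds add up to $O(\delta\log L)$.

\noindent{\bf Closing the loop.} We have shown that
\begin{equation}\label{loop}
\limsup_n\Big|u_n+\kappa\sum_{k\le L}\psi_ku_{n-k}\Big|\le C\kappa\delta\log L .
\end{equation}
Let $\Psi_L=\sum_{k\le L}\psi_kz^k$. Proposition \ref{typical}.B with $\nu=\eta/10$ gives $|\kappa\Psi_L|\le1/2$ on the unit circle. By Parseval and Cauchy--Schwarz, the coefficients of $(\kappa\Psi_L)^i$ have $\ell^1$ norm at most $\sqrt{iL+1}\,2^{-i}$. So those of $(1+\kappa\Psi_L)^{-1}$ have $\ell^1$ norm $O(\sqrt L)$. Inverting the convolution in \eqref{loop}, we obtain
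$$\delta\le C\kappa\sqrt L\,(\log L)\,\delta<\delta,$$
a contradiction.
\end{proof}

\section{The mean field does not converge}

Let $L^1_0$ be the space of integrable functions on $I$ with zero integral.

\begin{theorem}\label{lower}
Let $\lambda$ be typical and $\eta>0$. For all small $\epsilon>0$, the inequality
$$A(\rho_0)\ge\exp(-\epsilon^{-2-\eta})$$
holds in each of the following cases.
\begin{itemize}
\item[A.] For a residual set of probability densities, in the $L^1$ topology.
\item[B.] For almost every $\rho_0=\rho+\sum_it_iw_i$, with $t_i$ independent and uniform in $[-1,1]$. Here $\rho$ is any density of bounded variation, and $(w_i)$ is any sequence with dense span in $L^1_0$ such that $\sum\Var w_i<\infty$ and $\sum|w_i|\le\rho$.
\end{itemize}
\end{theorem}

In B one can take $\rho$ constant and the $w_i$ rapidly decreasing multiples of Legendre polynomials. The initial densities are then real analytic.

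Take $K,z_0,r_1,r_2,\chi$ from Proposition \ref{zero}, and put
$$\delta=\exp(-K\log^5K),\qquad\vartheta=\exp(-\tfrac1{10}\log^4K).$$
For any fixed $C$ and small $\kappa$, splitting the sum at $k=K\log^4K$ gives
\begin{equation}\label{kernel}
C\sum_{k\ge0}r_2^k\min(1,\lambda^k\sqrt\delta)\le\vartheta .
\end{equation}
Let $\mathcal E_m$ be the set of densities with $\Var\rho_0\le m$ and $|u_n|\le\delta$ for all $n\ge m$. It is compact in $L^1$, since each $u_n$ depends continuously on $\rho_0$.

\begin{proposition}\label{direction}
For every $\rho_0\in\mathcal E_m$ there is a nonempty open set $O\subset L^1_0$ such that $\rho_0-tw\notin\mathcal E_m$ for all $w\in O$ and all $t\ne0$.
\end{proposition}

\begin{proof}
By Proposition \ref{LY}.B and \eqref{close} there is $n_0\ge m$ such that every solution starting in $\mathcal E_m$ satisfies
$$\Var\rho_n\le C,\qquad|\rho_n-\bar\rho|_1\le C\sqrt\delta\qquad\text{for }n\ge n_0 .$$
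Here $C$ depends only on $\lambda$. Let $T_{j,n}$ refer to the solution that starts at $\rho_0$. For $w\in L^1_0$ put $g_n=\int|T_{0,n}y|\,w$. Given a time $\ell>n_0$, write
$$\|x\|_r^2=\sum_{n\ge0}|x_n|^2r^{2(n-\ell)},\qquad r\in\{r_1,r_2\}.$$
Let $O_\ell$ be the set of $w$ such that
\begin{itemize}
\item[i.] $|g_j|<3b\lambda^{j-\ell}$ for $j<n_0$,
\item[ii.] $\|g\|_r<K$ for both values of $r$,
\item[iii.] $|z_0^{-\ell}\hat g(z_0)|>1$.
\end{itemize}
This set is open, because $|g_n|\le b|w|_1$.

\noindent{\bf Step 1.} \emph{For large $\ell$, every $w\in O_\ell$ has the required property.}

Suppose that $\tilde\rho_0=\rho_0-tw\in\mathcal E_m$. The sequence $v=(u-\tilde u)/t$ is bounded, and Lemma \ref{diff} gives
\begin{equation}\label{gen}
F\hat v=-\kappa(\hat g+\hat e+\hat e')\qquad\text{for }|z|<1 .
\end{equation}
Here $e_n$ and $e_n'$ are the parts of $\sum_{j<n}(\psi_{n,j}-\psi_{n-j})v_j$ with $j\ge n_0$ and with $j<n_0$.

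For $j\ge n_0$ we have $|\psi_{n,j}-\psi_{n-j}|\le C\min(1,\lambda^{n-j}\sqrt\delta)$. By \eqref{kernel} and Young's inequality, $\|e\|_r\le\vartheta\|v\|_r$.

For $j<n_0$, condition i and induction in \eqref{main} give $|v_j|\le C'\lambda^{-\ell}$, with $C'$ independent of $\ell$, $w$ and $t$. Hence $\|e'\|_r=O((\lambda r)^{-\ell})$. Since $\lambda r_1>1$, this is at most $\vartheta$ for large $\ell$.

Parseval's identity on $|z|=r$ and Proposition \ref{zero}.B now give
$$e^{-\log^3K}\|v\|_r\le K+\vartheta\|v\|_r+\vartheta .$$
So $\|v\|_r\le4Ke^{\log^3K}$, and therefore $\|e+e'\|_r\le1/K$. Evaluate \eqref{gen} at $z_0$. Use Cauchy--Schwarz, with $r_1$ for the terms $n<\ell$ and $r_2$ for the terms $n\ge\ell$. We get
$$|z_0^{-\ell}\hat g(z_0)|\le C\sqrt K/K<1,$$
which contradicts iii.

\noindent{\bf Step 2.} \emph{$O_\ell$ is nonempty for arbitrarily large $\ell$.}

By Proposition \ref{LY}.A, an interval shorter than $1/3$ has a subinterval that is mapped affinely, in two steps, onto an interval at least $\lambda^2/2>1$ times as long as the original one. So for arbitrarily large $\ell$, $T_{0,\ell}$ maps some interval $Q_0\subset I$ affinely onto an interval $Q$ with $|Q|\ge1/3$.

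Take $y,y'\in Q$ with $|\chi(y)-\chi(y')|\ge1/(C\kappa)$, and let $x,x'\in Q_0$ be their preimages. Consider first $w=\delta_x-\delta_{x'}$. For $n\le\ell$ we have $|g_n|\le2b\lambda^{n-\ell}$. For $k\ge0$ we have $|g_{\ell+k}|\le b$ and
$$g_{\ell+k}=|T^ky|-|T^ky'|+O(\min(1,\delta\lambda^k)).$$
So i holds and $\|g\|_r\le C\sqrt K$. By \eqref{kernel},
$$z_0^{-\ell}\hat g(z_0)=\chi(y)-\chi(y')+O(1).$$
Thus ii and iii hold if $\kappa$ is small, independently of $m$ and $\ell$. Now replace the two Dirac masses by short atoms of integral one. By dominated convergence i, ii and iii still hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By Lemma \ref{osc}, $\limsup|u_n|\ge\delta$ implies $A(\rho_0)\ge\delta^2/C\ge\exp(-\epsilon^{-2-2\eta})$. So it suffices to show that $\rho_0$ avoids the closed sets
$$\mathcal F_m=\{\rho_0\colon|u_n|\le\delta\text{ for all }n\ge m\}.$$

\noindent{\bf Proof of A.} If $\mathcal F_m$ has nonempty interior, that interior contains a density $\rho_0$ of bounded variation that is bounded away from zero. Increase $m$ so that $m>\Var\rho_0$. Choose $w\in O$ of bounded variation. Then $\rho_0-tw\in\mathcal E_m$ for small $t$, which contradicts Proposition \ref{direction}.

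\noindent{\bf Proof of B.} The random density has bounded variation, so we must show that it avoids each $\mathcal E_m$ almost surely. For a finite rational combination $w$ of the $w_i$, consider the Borel set
$$\mathcal E_{m,w}=\mathcal E_m\setminus\bigcup_{t\ne0}(\mathcal E_m+tw).$$
By Proposition \ref{direction} these countably many sets cover $\mathcal E_m$. Each meets every line parallel to $w$ in at most one point. So it has probability zero, by Fubini's theorem.
\end{proof}

\section{Finitely many particles}

Start the particles independently in equilibrium. If the field acting on them were frozen at $h_*$, then by Hoeffding's inequality a deviation of fixed size in $h_n^N$ would take a time exponential in $N$. With the feedback a logarithmic time is enough.

\begin{theorem}\label{finite}
Let $\lambda$ be typical, $\eta>0$ and $\epsilon>0$ small. In \eqref{particles}, let the $x_i(0)/p$ be independent with density $\bar\rho$. Then, with probability tending to $1$ as $N\to\infty$,
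$$\max\big\{|h_n^N-h_*|\colon n\le\epsilon^{-2-\eta}\log N\big\}\ge\exp(-\epsilon^{-2-\eta}).$$
\end{theorem}

\begin{proof}
Keep $K,z_0,r_2,\chi,\delta,\vartheta$, and put $n_*=\lceil8K\log N\rceil$. Let $\Omega_N$ be the event that $|u_n|\le\delta$ for all $n\le n_*$. We show that its probability tends to zero. Write $\|x\|^2=\sum|x_n|^2r_2^{2n}$.

Let $\mu_0$ be the initial empirical measure and $\mathbb G=\sqrt N(\mu_0-\bar\rho)$. Apply Lemma \ref{diff} to $\mu_0$ and the equilibrium. Then $v=u$ and $\sqrt Ng_n=\mathbb G(|T_{0,n}|)$.

As the sequence $u$ varies, the functions $|T_{0,n}|$ form a uniformly bounded class. Its covering number at scale $t$ in the uniform norm is at most $(C\lambda^n/t)^n$. Dudley's entropy bound \cite[Section 2.14]{VW} says that $\mathbb E\sup|\mathbb G|$ over such a class is at most a constant times $\int_0^b\sqrt{1+\log(\text{covering number})}\,dt$. Hence
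$$\mathbb E\sqrt N|g_n|\le C(n+1).$$
So $\sqrt N\|g\|$ is tight. By induction in \eqref{main}, $\sqrt Nu_n$ is tight for each fixed $n$.

We have $F\hat u=-\kappa(\hat g+\hat e)$, where $e_n=\sum_{j<n}(\psi_{n,j}-\psi_{n-j})u_j$. The terms with $n>n_*$ are $O(n)$, and $r_2^{n_*}\le1/N$. On $\Omega_N$ the other terms are controlled by \eqref{kernel}, so
$$\|e\|\le\vartheta\|u\|+o(N^{-1/2}).$$
As in Step 1 above, Proposition \ref{zero}.B shows that $1_{\Omega_N}\sqrt N\|u\|$ and $1_{\Omega_N}\sqrt N\|e\|$ are tight. Evaluation at $z_0$ gives
\begin{equation}\label{vanish}
\sum_n\sqrt N(g_n+e_n)z_0^n=0 .
\end{equation}
Since $|z_0|<r_2$, on $\Omega_N$ the tails of this series are small in probability, uniformly in $N$.

Fix $n$. Lemma \ref{diff}.B gives $|e_n|\le C_n\max_{j<n}u_j^2$, so $\sqrt Ne_n\to0$ in probability. The derivative of $|T_{0,n}|-|T^n|$ tends to zero in $L^1(X)$ as $u_0,\dots,u_{n-1}\to0$. The supremum of the distribution function of $\mathbb G$ is tight, by Kolmogorov's theorem. Integrating by parts, $\sqrt Ng_n-\mathbb G(|T^n|)\to0$ in probability.

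So \eqref{vanish} implies that $1_{\Omega_N}\mathbb G(\chi)\to0$ in probability. But $\chi$ is continuous and not constant on the core. By the central limit theorem, $\mathbb G(\chi)$ converges in law to a Gaussian variable with no atom at $0$. Therefore the probability of $\Omega_N$ tends to zero.
\end{proof}

\heading{V. COMPARING WITH THE LITERATURE.}

\section{Mean-field coupled maps}

For \emph{smooth} expanding or Anosov maps, weak coupling leaves the equilibrium stable. See Keller \cite{Ke}, B\'alint, Keller, S\'elley and T\'oth \cite{BKST}, Galatolo \cite{G}, and Bahsoun, Liverani and S\'elley \cite{BLS}. Theorem \ref{lower} shows that this fails for piecewise expanding maps, although the uncoupled operator has a spectral gap.

Bardet, Keller and Zweim\"uller \cite{BKZ} and Bahsoun and Liverani \cite{BL} prove bifurcations at a positive coupling strength. S\'elley \cite{Se} gives a self-consistent system with several stationary densities at arbitrarily weak coupling. Here the coupling is arbitrarily weak and typical solutions converge to no stationary density at all.

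\section{The susceptibility function}

The series $\Psi$ is a susceptibility function. Its expression through the jumps of $\bar\rho$ was studied by Baladi \cite{B}. Baladi, Marmi and Sauzin \cite{BMS} showed that the unit circle is generically a natural boundary for such functions. The idea that the non-decaying coefficients $\psi_k$ destabilize the equilibrium comes from \cite{EP,CM}.

Schnellmann \cite{Sc} proved limit theorems for critical orbits in parameter space. De Lima and Smania \cite{LS} found the factor $\sqrt{\log(1/\delta)}$ in the response to a constant perturbation. Proposition \ref{LY} and the expansion in Lemma \ref{cumulant} use standard arguments. What we add are estimates at all frequencies at once, the location of a zero of $F$, and the nonlinear arguments of Part IV.

\section{What is not proved}

We determine the exponent $2$, but not the constant $C$ in $\exp(-C/\epsilon^2)$, and we do not exclude logarithmic corrections. The amplitude $A$ measures excursions that recur infinitely often, and we do not bound their frequency from below. In particular we do not decide Keller's version of the problem \cite{Ke}, in which time goes to infinity before $N$ does.

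\end{document}
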